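\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Tree}{\mathcal{T}}

\begin{document}

\title[Proper polynomial actions of surface groups]{Proper actions of surface groups on $\mathbb{R}^3$ by polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fundamental group of every closed surface of negative Euler characteristic acts freely and properly discontinuously on $\RR^3$ by polynomial automorphisms with integer coefficients. For affine maps this is impossible, by theorems of Fried--Goldman and Mess. The dimension three is optimal. We also construct proper polynomial actions on $\RR^3$ for fundamental groups of books of surfaces, and infinite-dimensional families of pairwise non-conjugate proper actions.
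\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

An action of a group $\Gamma$ on $\RR^n$ is \emph{properly discontinuous}, or simply \emph{proper}, if the set
\[
\{\gamma\in\Gamma \mid \gamma K\cap K\neq\emptyset\}
\]
is finite for every compact $K\subset\RR^n$. Milnor \cite{milnor} asked whether a group acting properly by affine maps has to be virtually polycyclic. Margulis \cite{margulis} showed that it need not be, by constructing proper affine actions of non-abelian free groups on $\RR^3$. The next candidates are the fundamental groups of closed surfaces of negative Euler characteristic, which we call \emph{surface groups}. Here the answer in dimension three is different. Fried and Goldman \cite{fried-goldman} reduced the problem to Lorentzian isometries, and Mess \cite{mess} excluded these, so no surface group acts properly and affinely on $\RR^3$. Danciger, Gu\'eritaud and Kassel \cite{dgk-coxeter} found proper affine actions of surface groups on $\RR^6$, and further examples in that dimension were given recently by Bridgeman, Canary and Sambarino \cite{bcs}. See \cite{ddgs} for a survey.

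\medskip

The affine group sits inside the group $\Aut(\RR^n)$ of polynomial maps with polynomial inverse, and Milnor's problems have a second history in this larger group. Benoist \cite{benoist} found a finitely generated nilpotent group with no proper cocompact affine action. Dekimpe and Igodt \cite{dekimpe-igodt} then showed that every virtually polycyclic group has a proper cocompact polynomial action of bounded degree, and Benoist and Dekimpe \cite{benoist-dekimpe} proved that this action is unique up to polynomial conjugacy.

In low dimensions, the known results for polynomial actions match the affine ones. Dekimpe and Petrosyan \cite{dekimpe-petrosyan} consider actions which come from an algebraic action of an algebraic group, a maximal reductive subgroup of which fixes a point. They show that a group acting properly in this way in dimension three is virtually polycyclic or virtually free. Such actions have bounded degree, whereas a finitely generated subgroup of $\Aut(\RR^n)$ usually does not. This leaves the following questions.

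Question 1. Does the theorem of Mess hold for polynomial actions? What is the least $n$ for which a surface group acts properly on $\RR^n$ by polynomial automorphisms?

Question 2. Do groups more complicated than surface groups act properly on $\RR^3$ by polynomial automorphisms?

Question 3. Do the proper polynomial actions of such groups depend on finitely many parameters up to conjugacy?

Our main theorem gives a negative answer to the first part of Question 1.

\begin{thm}\label{thm:main}
Let $\delta=y-z-x^2-1$. The polynomial automorphisms
\begin{align*}
R(x,y,z)&=(y,\;z,\;x),\\
S(x,y,z)&=(y-1,\;x+1,\;2x+2y-z),\\
V(x,y,z)&=\big(x,\;y-(2x+1)\delta,\;z-(2x-1)\delta\big)
\end{align*}
define a properly discontinuous action on $\RR^3$ of the group
\[
\Gamma=\langle\, R,S,V \mid R^3=S^2=V^2=1,\ V(RS)=(RS)V\,\rangle .
\]
Every surface group, orientable or not, is a subgroup of finite index in $\Gamma$. In particular, every surface group acts freely and properly discontinuously on $\RR^3$ by volume preserving polynomial automorphisms with integer coefficients.
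\end{thm}

The second part of Question 1 is then decided in the plane.

\begin{thm}\label{thm:plane}
A torsion-free group acts properly on $\RR^2$ by polynomial automorphisms if and only if it is a countable free group, $\Z^2$, or the fundamental group of the Klein bottle. Consequently, the least dimension of a proper polynomial action of a surface group is exactly three.
\end{thm}

For Question 2 we allow several surfaces to meet along a curve.

\begin{defn}\label{def:book}
Take finitely many circles, the \emph{bindings}, and a non-empty finite collection of compact connected orientable surfaces with non-empty boundary and negative Euler characteristic, the \emph{pages}. Assign an integer $d_b\ge1$ to each binding $b$. Attach each boundary component of each page to some binding $b$ by a $d_b$-sheeted covering map. If the resulting $2$-complex is connected, it is called a \emph{book of surfaces}.
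\end{defn}

Closed pages and non-orientable pages give nothing new, since they can be cut along simple closed curves. A one-sided curve becomes a binding with $d_b=2$. Books of surfaces include the spines of the books of $I$-bundles of $3$-manifold theory, when the pages of the latter have negative Euler characteristic.

\begin{thm}\label{thm:books}
The fundamental group of every book of surfaces acts freely and properly discontinuously on $\RR^3$ by polynomial automorphisms.
\end{thm}

The answer to Question 3 is also negative.

\begin{thm}\label{thm:deform}
To each polynomial $h\in\RR[t]$ which is non-negative on $\RR$ there corresponds a proper action $\rho_h:\Gamma\to\Aut(\RR^3)$, where $\rho_0$ is the action of Theorem \ref{thm:main}. If $h\neq h'$, then $\rho_h$ and $\rho_{h'}$ are not conjugate in $\Aut(\RR^3)$.
\end{thm}

\noindent{\it Remarks:}
\begin{enumerate}
\item The maps $R$ and $S$ define an affine action of the modular group $G=\PSL(2,\Z)$. The proofs rest on the inequality
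\[
\delta+\delta\circ g\le-\tfrac32 \qquad\text{for all } g\in G\setminus\langle RS\rangle,
\]
which holds at every point of $\RR^3$. Since $\delta\circ V=-\delta$, each of the maps $Vg$ increases $\delta$ by at least $3/2$.

\item The properness of the affine part is not new. Proper affine deformations of non-uniform lattices were constructed by Drumm \cite{drumm}, and those of the level two congruence subgroup were studied by Charette, Drumm and Goldman \cite{cdg}. Our action of $G$ is an infinitesimal strip deformation along the Farey triangulation, of the kind introduced by Thurston and used in \cite{dgk-arc}. The positivity in Lemma \ref{lem:increment} is the usual positivity for strip deformations. The quadratic and cubic invariants of a parabolic affine map also appear in the work of Choi, Drumm and Goldman \cite{choi-drumm-goldman}. What we add is the reflection $V$ in an invariant parabolic cylinder, which closes up the cusp, and the proof that properness survives.

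\item In \S\ref{s:fork}, an inequality at each vertex of a tree forces the edges with small values to form a connected set. This technique is due to Bowditch \cite{bowditch}, for Markoff triples. It was applied to polynomial automorphisms in any number of variables in \cite{htz}.

\item Cocompact polynomial actions on the plane were studied by Dekimpe \cite{dekimpe-plane}. We claim no novelty for the exclusion of surface groups in Theorem \ref{thm:plane}, and include a short proof for completeness.

\item Our actions on $\RR^3$ are not cocompact. They do not settle the polynomial version of the Auslander conjecture.
\end{enumerate}

\medskip

In \S\ref{s:setting} we describe the affine action of $G$ by quadratic forms placed on a trivalent tree, and prove the basic inequality. \S\ref{s:fork} contains a criterion for properness and the proof of Theorem \ref{thm:main}. Theorems \ref{thm:books} and \ref{thm:deform} are proved in \S\ref{s:books}, and some remaining problems are collected in \S\ref{s:further}. Theorem \ref{thm:plane} does not involve the modular group, and is proved in the Appendix.

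\section{Combinatorial setting and the basic inequality}\label{s:setting}

\subsection{The tree $\Delta$ and its regions}\label{ss:tree}
We use Conway's description \cite{conway} of the tree dual to the Farey triangulation. A \emph{region} is a pair $\pm u$, where $u\in\Z^2$ is primitive. A \emph{superbase} is a triple $(e_1,e_2,e_3)$ in $\Z^2$ with
\[
e_1+e_2+e_3=0,\qquad \det(e_1,e_2)=1,
\]
and it is identified with its negative. The group $G=\PSL(2,\Z)$ acts simply transitively on superbases.

The vertices of $\Delta$ are the sets $\{\pm e_1,\pm e_2,\pm e_3\}$. Each vertex carries three superbases, which are cyclic permutations of one another. The edges are the sets $\{\pm e_1,\pm e_2\}$. Such an edge joins the vertex whose third region is $\pm(e_1+e_2)$ to the vertex whose third region is $\pm(e_1-e_2)$. The graph $\Delta$ is a trivalent tree. The vertices containing a region $X$ span a bi-infinite geodesic $\partial X$, and we write $d(X,W)$ for the distance between $\partial X$ and $\partial W$.

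We need the following standard fact.
\begin{itemize}
\item[$(*)$] Remove the edge $\{\pm e_1,\pm e_2\}$ from $\Delta$. The regions $X$ for which $\partial X$ lies in the same component as $\partial(\pm(e_1+e_2))$ are those of the form $\pm(ae_1+be_2)$ with $a,b>0$. The regions for which $\partial X$ lies in the other component are those of the form $\pm(ce_1-de_2)$ with $c,d>0$.
\end{itemize}

\subsection{Shifted forms}\label{ss:forms}

\begin{defn}[Edge relations]
A \emph{shifted form} $f$ assigns a real quadratic form $f_v$ on $\RR^2$ to each vertex $v$ of $\Delta$, subject to the following rule. If $(e_1,e_2,e_3)$ is a superbase at $v$, and $v'$ is the other end of the edge $\{\pm e_1,\pm e_2\}$, then
\begin{equation}\label{eqn:edge}
f_{v'}(me_1+ne_2)=f_v(me_1+ne_2)+m^2-n^2 .
\end{equation}
\end{defn}

Crossing the same edge in the opposite direction uses the superbase $(e_2,-e_1,e_1-e_2)$ at $v'$, and gives the same relation. Since $\Delta$ is a tree, a shifted form can be prescribed freely at one vertex, and is then determined.

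The \emph{coordinates} of $f$ at a superbase $(e_1,e_2,e_3)$ at $v$ are
\[
(x,y,z)=\big(f_v(e_1),\,f_v(e_2),\,f_v(e_3)\big).
\]
They determine $f_v$. The coordinates at $(e_2,e_3,e_1)$ are $R(x,y,z)$. By \eqref{eqn:edge} and the parallelogram law, the coordinates at $(e_2,-e_1,e_1-e_2)$ are $S(x,y,z)$. Hence the coordinates at $(e_1,e_2-e_1,-e_2)$ are $T(x,y,z)$, where $T=RS$, that is,
\begin{equation}\label{eqn:T}
T(x,y,z)=(x+1,\;2x+2y-z,\;y-1).
\end{equation}

Fix a superbase, called the \emph{root}, and let $X_0$ be its first region. We identify the set of shifted forms with $\RR^3$ by taking coordinates at the root. The group $G$ acts on shifted forms by $(gf)_{gv}=f_v\circ g^{-1}$. The coordinates of $gf$ at the root are the coordinates of $f$ at the image of the root under $g^{-1}$. So the usual generators of $G\cong\Z/3*\Z/2$ act as $R$ and $S$, and we denote them by the same letters. The stabilizer of $X_0$ in $G$ is $\langle T\rangle$.

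\subsection{Straightening the parabolic}\label{ss:straight}
Put
\begin{equation}\label{eqn:invariants}
\delta=y-z-x^2-1,\qquad q=3(y+z)-2x^3-(6\delta+1)x .
\end{equation}

\begin{lem}\label{lem:straight}
The map $\Phi=(x,\delta,q)$ is a polynomial automorphism of $\RR^3$. In these coordinates
\[
T(x,\delta,q)=(x+1,\delta,q),\qquad V(x,\delta,q)=(x,-\delta,q).
\]
\end{lem}

\begin{proof}
By \eqref{eqn:invariants}, $y-z$ and $y+z$ are polynomials in $x,\delta,q$, so $\Phi$ is an automorphism.

By \eqref{eqn:T}, the map $T$ adds $2x+1$ to both $y-z$ and $x^2$, so it preserves $\delta$. It adds
\[
2(y-z)+2x-1=2\delta+2x^2+2x+1
\]
to $y+z$. It therefore changes $q$ by
\[
(6\delta+6x^2+6x+3)-(6x^2+6x+2)-(6\delta+1)=0 .
\]
The map $V$ fixes $x$ and adds $-2\delta$ to $y-z$, so it sends $\delta$ to $-\delta$. It adds $-4x\delta$ to $y+z$, so it changes $q$ by $-12x\delta+12x\delta=0$.
\end{proof}

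In particular $V$ is an involution commuting with $T$, so $R,S,V$ do define an action of $\Gamma$.

\subsection{Depth and slope}\label{ss:depth}

\begin{defn}
Let $f$ be a shifted form and $X$ a region. The \emph{depth} of $f$ at $X$ is
\[
\delta_X(f)=y-z-x^2-1,
\]
where $(x,y,z)$ are the coordinates of $f$ at any superbase whose first region is $X$.
\end{defn}

The coordinates at two such superbases differ by a power of $T$, so $\delta_X$ is well defined by Lemma \ref{lem:straight}. It is a quadratic polynomial on $\RR^3$, and
\begin{equation}\label{eqn:equivariant}
\delta_{X_0}=\delta,\qquad \delta_{gX}=\delta_X\circ g^{-1}\quad(g\in G).
\end{equation}

For distinct regions $X=\pm u$ and $W=\pm w$ and a quadratic form $\varphi$, define the \emph{slope}
\[
L_{X,W}(\varphi)=-\frac{\varphi(u+w)-\varphi(u)-\varphi(w)}{\det(u,w)} .
\]
The numerator is symmetric and bilinear in $u,w$. So the slope does not depend on the signs of $u$ and $w$, it is linear in $\varphi$, and $L_{W,X}=-L_{X,W}$.

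\begin{lem}\label{lem:ends}
Let $X\ne W$ be regions, and let $v$ be a vertex of $\partial X$ at minimal distance from $\partial W$. Then every shifted form $f$ satisfies
\[
\delta_X(f)\le L_{X,W}(f_v)-\tfrac34 .
\]
\end{lem}

\begin{proof}
Let $(e_1,e_2,e_3)$ be the superbase at $v$ with $X=\pm e_1$, and let $(x,y,z)$ be the coordinates of $f$ there. Either $W$ is one of $\pm e_2,\pm e_3$, or the edge $\{\pm e_2,\pm e_3\}$ separates $\partial W$ from $v$. By $(*)$, in both cases $W=\pm w$ where $w=ce_2-de_3$ with $c,d\ge0$. Thus $w=me_1+ne_2$, where $m=d$ and $n=c+d>0$, so that $0\le m/n\le1$. We have
\[
f_v(e_1+w)-f_v(e_1)-f_v(w)=2mx+n(z-x-y),\qquad \det(e_1,w)=n .
\]
Hence $L_{X,W}(f_v)=y-z+(1-2m/n)x$, and
\[
\delta_X(f)-L_{X,W}(f_v)=-x^2-(1-2m/n)x-1\le-x^2+|x|-1\le-\tfrac34 .\qedhere
\]
\end{proof}

\subsection{Growth along a geodesic}\label{ss:growth}

\begin{lem}\label{lem:increment}
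Let $X\ne W$ be regions with $d(X,W)=N\ge1$, and let $v_0,\dots,v_N$ be the shortest path from $\partial X$ to $\partial W$. For a shifted form $f$, put
\[
\alpha_i=L_{X,W}(f_{v_i})-L_{X,W}(f_{v_{i-1}}),\qquad 1\le i\le N .
\]
Then $\alpha_i>0$ for all $i$, and $\alpha_i+\alpha_{i+1}\ge1$ for $i<N$.
\end{lem}

\begin{proof}
Let $(e_1,e_2,e_3)$ be the superbase at $v_{i-1}$ for which the edge to $v_i$ is $\{\pm e_1,\pm e_2\}$. This edge separates $\partial X$ from $\partial W$. By $(*)$, we can write $X=\pm u$ and $W=\pm w$ with
\[
u=ae_1+be_2,\qquad w=ce_1-de_2,\qquad a,b,c,d>0 .
\]
Put $r=a/b$ and $s=c/d$. By \eqref{eqn:edge}, $\alpha_i$ is the slope of the form $m^2-n^2$. As $\det(u,w)=-(ad+bc)$, we get
\begin{equation}\label{eqn:alpha}
\alpha_i=\frac{2(ac+bd)}{ad+bc}=\frac{2(rs+1)}{r+s}>0 .
\end{equation}

Now let $i<N$. Then $W\neq\pm(e_1-e_2)$, so $s\ne1$. If $s>1$, the basis attached to the next edge is $(e_1,e_2-e_1)$, and $(r,s)$ is replaced by $(r+1,s-1)$. If $s<1$, that basis is $(e_1-e_2,e_2)$, and $(1/r,1/s)$ is replaced by $(1/r+1,1/s-1)$. The expression \eqref{eqn:alpha} is unchanged when $r$ and $s$ are both inverted, so it is enough to treat $s>1$.

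If $1<s\le2$, then $2(rs+1)\ge r+s$, so $\alpha_i\ge1$. If $s>2$, then $r'=r+1$ and $s'=s-1$ both exceed $1$. Hence $r's'+1>r'+s'$, and $\alpha_{i+1}>2$.
\end{proof}

The next proposition is the basic inequality.

\begin{prop}\label{prop:basic}
For any two distinct regions $X$ and $W$, we have
\[
\delta_X+\delta_W\le-\tfrac32-\lfloor d(X,W)/2\rfloor
\]
at every point of $\RR^3$.
\end{prop}

\begin{proof}
Let $v_0,\dots,v_N$ be a shortest path from $\partial X$ to $\partial W$, where $N=0$ is allowed. Apply Lemma \ref{lem:ends} to $(X,W)$ at $v_0$ and to $(W,X)$ at $v_N$. This gives
\[
\delta_X(f)+\delta_W(f)\le L_{X,W}(f_{v_0})-L_{X,W}(f_{v_N})-\tfrac32
=-\tfrac32-\sum_{i=1}^N\alpha_i .
\]
By Lemma \ref{lem:increment}, the last sum is at least $\lfloor N/2\rfloor$.
\end{proof}

\begin{cor}\label{cor:finite}
Let $K\subset\RR^3$ be compact and let $B>0$. Then only finitely many regions $W$ satisfy $\delta_W\ge-B$ at some point of $K$.
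\end{cor}

\begin{proof}
Fix a vertex $v$, and let $M$ be a bound on $K$ for $|\delta_X|$ as $X$ runs over the three regions of $v$. Suppose that $\partial W$ is at distance $N\ge1$ from $v$. Let $X$ be the region of $v$ which does not belong to the first edge of the path from $v$ to $\partial W$. Then $d(X,W)=N$, so $\delta_W\le M-\lfloor N/2\rfloor$ on $K$. The condition in the statement therefore bounds $N$, and only finitely many geodesics $\partial W$ meet a given ball in $\Delta$.
\end{proof}

\section{Fork conditions and proper discontinuity}\label{s:fork}

\subsection{The fork conditions}\label{ss:conditions}
Let $\Tree$ be a tree whose vertices are of two types, called \emph{pages} and \emph{bindings}, such that each edge joins a page to a binding. Vertices may have infinite valence. Let a group $\Lambda$ act on $\Tree$ preserving the types, and on $\RR^n$ by homeomorphisms. Suppose that each edge $e$ carries a continuous function $\delta_e:\RR^n\to\RR$, and that
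\[
\delta_{\gamma e}=\delta_e\circ\gamma^{-1}\qquad(\gamma\in\Lambda).
\]
We consider the following \emph{fork conditions}.
\begin{itemize}
\item[(F1)] If $e\ne e'$ meet at a page, then $\delta_e+\delta_{e'}\le-1$.
\item[(F2)] If $e\ne e'$ meet at a binding, then $\delta_e+\delta_{e'}\ge0$.
\item[(F3)] For each vertex, each compact $K\subset\RR^n$ and each $B>0$, only finitely many edges $e$ at that vertex satisfy $|\delta_e|\le B$ at some point of $K$.
\item[(F4)] The stabilizer of some edge acts properly on $\RR^n$.
\end{itemize}
By equivariance, it is enough to check (F1)--(F3) at one vertex of each orbit. Condition (F3) is automatic at a vertex of finite valence.

\subsection{Connectedness of the set of small edges}
For $p\in\RR^n$ and $B>0$, let
\[
\E_p(B)=\{e \mid |\delta_e(p)|\le B\}.
\]

\begin{lem}\label{lem:connected}
Assume {\rm(F1)} and {\rm(F2)}. Let $e_0,\dots,e_m$ be the consecutive edges of a geodesic in $\Tree$, with $e_0,e_m\in\E_p(B)$. Then every $e_i$ lies in $\E_p(B)$, and $m\le4B+1$.
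\end{lem}

\begin{proof}
Travel along the geodesic from $e_0$ to $e_m$. Put $\kappa_i=\delta_{e_i}(p)$ if $e_i$ is traversed towards a page, and $\kappa_i=-\delta_{e_i}(p)$ if it is traversed towards a binding.

If $e_i$ and $e_{i+1}$ meet at a page, then (F1) gives $\kappa_{i+1}-\kappa_i\ge1$. If they meet at a binding, then (F2) gives $\kappa_{i+1}-\kappa_i\ge0$. Hence
\[
-B\le\kappa_0\le\kappa_1\le\dots\le\kappa_m\le B,
\]
which is the first claim. The two types of vertex alternate, so $\lfloor m/2\rfloor\le\kappa_m-\kappa_0\le2B$.
\end{proof}

\subsection{A criterion for properness}

\begin{prop}\label{prop:criterion}
If {\rm(F1)--(F4)} hold, then $\Lambda$ acts properly discontinuously on $\RR^n$.
\end{prop}

\begin{proof}
Let $e_0$ be an edge whose stabilizer $\Lambda_0$ acts properly. Let $K\subset\RR^n$ be compact, and choose $B>\max_K|\delta_{e_0}|$. Put $\E=\bigcup_{p\in K}\E_p(B)$.

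Each set $\E_p(B)$ with $p\in K$ contains $e_0$. By Lemma \ref{lem:connected}, the edges of $\E$ form a subtree of bounded diameter. This subtree is locally finite by (F3), so $\E$ is finite.

Suppose that $p\in K$ and $\gamma p\in K$. Then
\[
|\delta_{\gamma^{-1}e_0}(p)|=|\delta_{e_0}(\gamma p)|\le B,
\]
so $\gamma^{-1}e_0\in\E$. Thus $\gamma$ lies in one of finitely many cosets $\Lambda_0\gamma_1,\dots,\Lambda_0\gamma_k$, which depend only on $K$. For each $j$, only finitely many $\lambda\in\Lambda_0$ satisfy $\lambda(\gamma_jK)\cap K\ne\emptyset$. This leaves finitely many possibilities for $\gamma$.
\end{proof}

\subsection{Properly discontinuous action of $\Gamma$ on $\RR^3$}\label{ss:main}
We treat the actions of Theorems \ref{thm:main} and \ref{thm:deform} together. For $h\in\RR[t]$, define $V_h\in\Aut(\RR^3)$ in the coordinates of Lemma \ref{lem:straight} by
\[
V_h(x,\delta,q)=(x,\;h(q)-\delta,\;q).
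\]
This is an involution commuting with $T$, and $V_0=V$. Let $\rho_h$ be the action of $\Gamma$ in which the three generators act as $R$, $S$ and $V_h$.

\begin{prop}\label{prop:rhoh}
If $h\ge0$ on $\RR$, then $\rho_h$ is properly discontinuous.
\end{prop}

\begin{proof}
The presentation of $\Gamma$ says that
\begin{equation}\label{eqn:amalgam}
\Gamma=G*_{\langle T\rangle}\big(\langle T\rangle\times\langle V\rangle\big).
\end{equation}
Let $\Tree$ be the Bass--Serre tree of this amalgam \cite{serre}. Its pages are the cosets of $G$, its bindings are the cosets of $\langle T\rangle\times\langle V\rangle$, and its edges are the cosets of $\langle T\rangle$. To the edge $\gamma\langle T\rangle$ assign the function $\delta\circ\rho_h(\gamma)^{-1}$. This is well defined because $T$ preserves $\delta$.

The edges at the page $G$ correspond bijectively to the regions, by $g\langle T\rangle\mapsto gX_0$. By \eqref{eqn:equivariant}, their functions are the depths $\delta_X$. So (F1) follows from Proposition \ref{prop:basic}, and (F3) at this vertex follows from Corollary \ref{cor:finite}.

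There are two edges at the binding $\langle T\rangle\times\langle V\rangle$. Their functions are $\delta$ and $h(q)-\delta$, whose sum is non-negative. This is (F2).

Finally $T$ is conjugate to a translation, which gives (F4). Proposition \ref{prop:criterion} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Properness is the case $h=0$ of Proposition \ref{prop:rhoh}. The maps $R,S,V$ have integer coefficients and finite order, and their Jacobians are $1,1,-1$. Hence all elements of $\Gamma$ act with integer coefficients and preserve volume.

The group $\Gamma$ is the fundamental group of a closed hyperbolic $2$-orbifold, namely a disc with mirror boundary and two cone points of orders $2$ and $3$. Its Euler characteristic is $1-\frac12-\frac23=-\frac16$. Consider the surjection $\Gamma\to\Z/6$ given by
\[
R\mapsto2,\qquad S\mapsto3,\qquad V\mapsto3 .
\]
By \eqref{eqn:amalgam}, every non-trivial element of finite order in $\Gamma$ is conjugate to $R^{\pm1}$, $S$ or $V$. So the kernel is torsion-free. It is the fundamental group of a closed surface of Euler characteristic $-1$, that is, of the connected sum $\Sigma$ of a torus and a projective plane.

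The covers of $\Sigma$ induced by finite covers of the torus give all the non-orientable closed surfaces of negative Euler characteristic. The orientation cover of $\Sigma$ has genus two, and is covered by every closed orientable surface of genus at least two. Thus every surface group has finite index in $\Gamma$. A proper action of a torsion-free group is free, which completes the proof.
\end{proof}

\section{Books of surfaces and deformations}\label{s:books}

Let $Y$ be a book of surfaces. Then $\pi_1(Y)$ is the fundamental group of a graph of groups, with a vertex for each page $P$, a vertex for each binding $b$, and an edge $e$ for each boundary component of a page. Write $t_b$ for a generator of $\pi_1(b)$. If $e$ joins $P$ to $b$, write $c_e\in\pi_1(P)$ for the generator of the boundary subgroup which is identified with $t_b^{d_b}$. We construct an action for each vertex and then glue.

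\subsection{Pages}\label{ss:pages}
Choose an ideal triangulation of the interior of a page $P$, and realize it by ideal hyperbolic triangles glued without shearing. The universal cover is then the Farey triangulation. This identifies $\pi_1(P)$ with a torsion-free subgroup $G_P$ of finite index in $G$.

The boundary components $e$ of $P$ correspond to the $G_P$-orbits of regions. In the orbit corresponding to $e$ there is a region $X_e$ whose stabilizer in $G_P$ is $\langle c_e\rangle$. Choose $g_e\in G$ with $g_eX_e=X_0$. Then
\begin{equation}\label{eqn:ge}
g_ec_eg_e^{-1}=T^{n_e}\quad\text{for some integer } n_e\ne0,\qquad \delta_{X_e}=\delta\circ g_e .
\end{equation}
Let $G_P$ act on a copy $E_P$ of $\RR^3$ by the affine action of \S\ref{ss:forms}.

\subsection{Bindings}\label{ss:bindings}
For a binding $b$, put $d=d_b$, and let $t_b$ act on $E_b=\RR\times\CC\cong\RR^3$ as the screw motion
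\[
t_b(\xi,\zeta)=(\xi+1,\;e^{2\pi i/d}\zeta).
\]
For an angle $\theta$, write $e^{-i\theta}\zeta=u_\theta+iw_\theta$ with $u_\theta,w_\theta$ real, and put
\[
D_\theta=u_\theta+w_\theta^2+C .
\]
Choose angles $\theta_e$, one for each edge $e$ at $b$, which are distinct modulo $2\pi/d$. Let $\Theta_b$ be the finite set of angles $\theta_e+2\pi j/d$, where $0\le j<d$. These angles are distinct modulo $2\pi$.

\begin{lem}\label{lem:binding}
If the constant $C$ is large enough, then $D_\theta+D_{\theta'}\ge0$ for all distinct $\theta,\theta'\in\Theta_b$.
\end{lem}

\begin{proof}
It suffices to show that $u_\theta+u_{\theta'}+w_\theta^2+w_{\theta'}^2$ is bounded below. If $\theta'\equiv\theta+\pi$ modulo $2\pi$, the linear terms cancel. Otherwise $w_\theta$ and $w_{\theta'}$ are linearly independent, so the quadratic part is positive definite in $\zeta$.
\end{proof}

We fix such a constant $C$ for each binding.

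\subsection{Gluing}

\begin{proof}[Proof of Theorem \ref{thm:books}]
For an edge $e$ joining $P$ to $b$, define $\psi_e:E_b\to E_P$ by
\[
\psi_e(\xi,\zeta)=g_e^{-1}\Phi^{-1}\big(n_e\xi/d_b,\;D_{\theta_e}(\zeta),\;w_{\theta_e}(\zeta)\big).
\]
This is a polynomial map with polynomial inverse. The map $t_b^{d_b}$ adds $d_b$ to $\xi$ and fixes $\zeta$. So Lemma \ref{lem:straight} and \eqref{eqn:ge} give
\begin{equation}\label{eqn:glue}
\psi_e\,t_b^{d_b}\,\psi_e^{-1}=c_e,\qquad \delta_{X_e}\circ\psi_e=D_{\theta_e}.
\end{equation}

Choose a maximal subtree of the graph. The group $\pi_1(Y)$ is generated by the vertex groups and by letters $s_e$, subject to the relations $s_et_b^{d_b}s_e^{-1}=c_e$ for all $e$, and $s_e=1$ for $e$ in the subtree. Use the maps $\psi_e$ along the subtree to identify all the spaces $E_P$ and $E_b$ with a single $\RR^3$, and let each $s_e$ act as $\psi_e$. By \eqref{eqn:glue}, this defines a polynomial action of $\pi_1(Y)$.

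The edges of the Bass--Serre tree are the cosets $\gamma\langle c_e\rangle$, with one family of cosets for each $e$. Such an edge joins the page $\gamma G_P$ to the binding $\gamma s_e\langle t_b\rangle$. Assign to it the function $\delta_{X_e}\circ\gamma^{-1}$, which is well defined because $c_e$ fixes $X_e$.

The edges at the page $G_P$ correspond bijectively to the regions, and their functions are the depths $\delta_X$ on $E_P$. So (F1) and (F3) hold there, by Proposition \ref{prop:basic} and Corollary \ref{cor:finite}.

The edges at the binding $\langle t_b\rangle$ are the cosets $t_b^js_e^{-1}\langle c_e\rangle$, where $e$ is an edge at $b$ and $0\le j<d_b$. There are finitely many of them. By \eqref{eqn:glue}, their functions are
\[
\delta_{X_e}\circ\psi_e\circ t_b^{-j}=D_{\theta_e+2\pi j/d_b}.
\]
So (F2) holds by Lemma \ref{lem:binding}.

Each $c_e$ is conjugate to a non-trivial translation, so (F4) holds. By Proposition \ref{prop:criterion} the action is proper. The vertex groups are torsion-free, hence so is $\pi_1(Y)$, and the action is free.
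\end{proof}

\subsection{Deformations}

\begin{lem}\label{lem:centralizer}
The only element of $\Aut(\RR^3)$ commuting with $R$ and $S$ is the identity.
\end{lem}

\begin{proof}
Let $H$ be the Zariski closure of $G$ in the affine group. The linear part of the action of $G$ is its action on binary quadratic forms. This representation is irreducible, and its image is Zariski dense in $\SO(2,1)$. The translations in $H$ form an invariant subspace, which is therefore $0$ or $\RR^3$.

Suppose that it is $0$. Then the Lie algebra of $H$ is identified with a non-zero $G$-invariant subalgebra of $\mathfrak{so}(2,1)$, hence with $\mathfrak{so}(2,1)$ itself. The identity component of $H$ is thus semisimple, and so fixes a point of $\RR^3$. But it contains a non-trivial power of $T$, which has no fixed point. We conclude that $H$ contains all translations.

Now let $\phi\in\Aut(\RR^3)$ commute with $G$. The affine maps commuting with $\phi$ form a Zariski closed set, so $\phi$ commutes with $H$. Since $\phi$ commutes with all translations, it is a translation. Its vector is fixed by the linear part of $G$, and is therefore zero.
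\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deform}]
The actions $\rho_h$ are proper by Proposition \ref{prop:rhoh}. An automorphism conjugating $\rho_h$ to $\rho_{h'}$ commutes with $R$ and $S$, so it is the identity by Lemma \ref{lem:centralizer}. Then $V_h=V_{h'}$, and $h=h'$.
\end{proof}

\section{Further directions}\label{s:further}
We close with some problems which our methods leave open.
\begin{enumerate}
\item Must a group acting properly and cocompactly on $\RR^n$ by polynomial automorphisms be virtually polycyclic? Theorem \ref{thm:main} shows that, once the degrees are unrestricted, the conclusion can fail for proper actions of groups of cohomological dimension $n-1$.

\item The quotients of $\RR^3$ in Theorem \ref{thm:books} are open $3$-manifolds homotopy equivalent to books of surfaces. We expect them to be the interiors of books of $I$-bundles, but we have not proved this.

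\item All of our groups split over cyclic subgroups. Can the fundamental group of a compact acylindrical hyperbolic $3$-manifold with non-empty boundary act properly on $\RR^3$ by polynomial automorphisms?

\item Proposition \ref{prop:basic} uses the positivity of squares. What is the least $n$ for which a surface group acts properly on $\CC^n$ by complex polynomial automorphisms?
\end{enumerate}

\section*{Appendix: Polynomial automorphisms of the plane}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
The group $\Z^2$ and the Klein bottle group act properly by Euclidean isometries. For free groups, consider the involutions and functions
\begin{align*}
b_1(x,y)&=(2y^2+2-x,\;y), & \delta_1&=x-y^2-1,\\
b_2(x,y)&=(-2y^2-2-x,\;y), & \delta_2&=-x-y^2-1,\\
b_3(x,y)&=(x,\;2x^2+2-y), & \delta_3&=y-x^2-1 .
\end{align*}
We have $\delta_i\circ b_i=-\delta_i$. Since $\pm t-t^2\le\frac14$, we also have $\delta_i+\delta_j\le-\frac32$ for $i\ne j$.

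Regard $\Z/2*\Z/2*\Z/2$ as the fundamental group of a graph of groups with one page, carrying the trivial group, joined to three bindings carrying the groups $\langle b_i\rangle$. Assign $\delta_1,\delta_2,\delta_3$ to the three edges at a page of the Bass--Serre tree, and extend equivariantly. The tree is locally finite, its edge stabilizers are trivial, and (F1) and (F2) have just been checked. By Proposition \ref{prop:criterion}, the free product acts properly on $\RR^2$. It contains every countable free group.

\medskip

Conversely, let a torsion-free group $\Lambda$ act properly on $\RR^2$ by polynomial automorphisms. The action is free, so $\Lambda$ is the fundamental group of the surface $\RR^2/\Lambda$. If this surface is not compact, then $\Lambda$ is a countable free group. If it is a torus or a Klein bottle, there is nothing to prove. It remains to exclude the case where $\Lambda$ is a surface group.

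By the theorem of Jung and van der Kulk \cite{jung,vdk}, $\Aut(\RR^2)$ is the amalgamated product, over their intersection, of the affine group $\Aff(\RR^2)$ and the solvable group of maps
\[
(x,y)\mapsto(ax+p(y),\;by+c),\qquad ab\ne0,\quad p\in\RR[y].
\]
Let $\Lambda$ act on the associated tree. We claim that its vertex stabilizers are solvable. This is clear for conjugates of the second factor. For the first, let $A\subset\Aff(\RR^2)$ act freely. The linear part of each element of $A$ has $1$ as an eigenvalue. The linear parts of the elements of $[A,A]$ also have determinant $1$, so they are unipotent. By Kolchin's theorem $[A,A]$ is solvable, and hence so is $A$. This proves the claim.

A solvable subgroup of a surface group is trivial or infinite cyclic. In particular $\Lambda$ fixes no vertex. Being finitely generated, it has a minimal invariant subtree with finite quotient \cite{serre}. A surface group does not split over the trivial group, so all edge stabilizers in this subtree are non-trivial. Thus $\Lambda$ is the fundamental group of a finite graph of infinite cyclic groups. Its Euler characteristic is then zero, which is a contradiction.

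\medskip

Finally, a proper action on $\RR$ gives one on $\RR^2$ by letting the group act trivially on the second coordinate. So a surface group has no proper polynomial action in dimension less than three, and it has one in dimension three by Theorem \ref{thm:main}.
\end{proof}

\end{document}
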